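\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}

\title[The $C^{2,\alpha}$-stability conjecture]{The $C^{2,\alpha}$-stability conjecture\\ for geodesic flows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\geq2$, and let $\alpha=(160n)^{-2}$. We show that every smooth Riemannian metric on $M$ whose geodesic flow is not Anosov is a $C^{2,\alpha}$ limit of conformal metrics with an elliptic closed geodesic. It follows that the $C^{2,\alpha}$-structurally stable geodesic flows are exactly the Anosov ones. The proof rests on a bound for the length of closed pseudo-orbits and on a variational criterion for closing them.
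\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The search for elliptic closed geodesics goes back to Poincar\'e \cite{Poi}, who asserted that every convex sphere carries a simple one. Grjuntal \cite{Grj} disproved this, and the question survived as one about generic metrics. Contreras and Oliveira \cite{CO} found an elliptic closed geodesic on a $C^2$-generic 2-sphere. Contreras and Mazzucchelli \cite{CM} then proved that, on any closed surface, the metrics having an elliptic closed geodesic or an Anosov geodesic flow contain a $C^2$-open dense set. In this paper we extend their theorem to all dimensions and, at the same time, to a topology finer than $C^2$.

Throughout, $M$ is a closed connected manifold of dimension $n\geq2$, metrics and conformal factors are $C^\infty$, and we write
\[
g_u:=(1+u)^2g,\qquad b:=\frac1{160\,n},\qquad \alpha:=b^2 .
\]
We call a closed geodesic \emph{elliptic} when it has a Floquet multiplier in $S^1\setminus\{\pm1\}$.

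\begin{MainThm}\label{t:main}
Let $g$ be a Riemannian metric on $M$ whose geodesic flow is not Anosov. There are arbitrarily $C^{2,\alpha}$-small functions $u$ such that $g_u$, and every metric $C^2$-close to $g_u$, has an elliptic closed geodesic.

In particular, there is a $C^2$-open set of metrics, $C^{2,\alpha}$-dense in every conformal class, each of whose elements has an elliptic closed geodesic or an Anosov geodesic flow.
\end{MainThm}

One cannot ask for all the multipliers to lie on $S^1$, because there are partially hyperbolic geodesic flows that are not Anosov \cite{CaP}. An Anosov geodesic flow forces $\pi_1(M)$ to grow exponentially \cite{Kli}, and this gives the following.

\begin{Cor}
If $\pi_1(M)$ has subexponential growth, for instance if $M$ is a sphere or a torus of any dimension, then a $C^{2,\alpha}$-open dense set of metrics on $M$ have an elliptic closed geodesic.
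\end{Cor}

The geodesic flow of $g$ is \emph{$C^{2,\alpha}$-structurally stable} when it is orbit equivalent to the geodesic flow of every metric $C^{2,\alpha}$-close to $g$. This is a priori weaker than $C^2$-structural stability. It corresponds to the $C^{1,\alpha}$ topology on vector fields, whereas Ma\~n\'e's solution \cite{Man} of the Palis--Smale stability conjecture concerns the $C^1$ topology.

\begin{MainThm}\label{t:stability}
For a Riemannian metric $g$ on $M$, the following are equivalent.
\begin{itemize}
\item[(i)] The geodesic flow of $g$ is Anosov.
\item[(ii)] The geodesic flow of $g$ is $C^{2,\alpha}$-structurally stable.
\item[(iii)] All metrics $C^{2,\alpha}$-close to $g$ have only hyperbolic closed geodesics.
\item[(iv)] All metrics $C^{2,\alpha}$-close to $g$ are without conjugate points.
\end{itemize}
\end{MainThm}

In the $C^2$ topology, (ii)$\Rightarrow$(i) was proved for surfaces in \cite{CM}, and for certain manifolds without conjugate points by Rifford and Ruggiero \cite{RR}. The $C^2$ version of (iii)$\Rightarrow$(i) was proved for surfaces by Knieper and Schulz \cite{KS}, who conjectured it in all dimensions. The $C^2$ version of (iv)$\Rightarrow$(i) is a theorem of Ruggiero \cite{Rug}.

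The model for Theorem~\ref{t:main} is Newhouse's dichotomy \cite{New} for $C^2$ Hamiltonians. Its proof uses Pugh's closing lemma \cite{Pug} and perturbations of the linearized flow. Both tools are tied to the $C^1$ topology on vector fields, and both use perturbations that are local in phase space, which a change of metric never is. For geodesic flows, Rifford \cite{Rif} proved a closing lemma for $C^1$-small changes of the metric, and Liu and Ures \cite{LU} recently proved a $C^\infty$ one on surfaces. We use neither.

Our exponent $\alpha$ is small and has not been optimized. The most desirable statement would be Theorem~\ref{t:main} in the $C^\infty$ topology. Our arguments do not reach it, nor do they reach all exponents below $1$, even on surfaces.

\subsection{Hyperbolicity and closing}
Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$ of $g$, and $\Per(g)\subset SM$ the union of its closed orbits. As in \cite{CM}, we first show that $\overline{\Per(g)}$ is hyperbolic, and then that it fills $SM$.

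\begin{MainThm}\label{t:hyp}
If all closed geodesics of $g_u$ are hyperbolic whenever $u$ is sufficiently $C^{2,1/20}$-small, then $\overline{\Per(g)}$ is a hyperbolic set.
\end{MainThm}

Under the stronger hypothesis in which all $C^2$-small perturbations are allowed, this is due to Contreras and Paternain \cite{CP} on surfaces, to Contreras \cite{Con} in general, and to Lazrag, Rifford, and Ruggiero \cite{LRR} within a conformal class. These proofs use versions of Franks' lemma. We instead let the perturbation depend on the position of the perturbed geodesic, and find both by a fixed point argument.

A \emph{basic set} is a compact, locally maximal, transitive hyperbolic set with dense closed orbits. We regard geodesics of $g_u$ as curves in $SM$ by normalizing their velocity.

\begin{MainThm}\label{t:closing}
Let $\Lambda\subsetneq SM$ be a finite disjoint union of basic sets, invariant under $z\mapsto-z$. There are a neighborhood $V$ of $\Lambda$ and arbitrarily $C^{2,\alpha}$-small functions $u$ such that $g_u$ has a closed geodesic not contained in $V$.
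\end{MainThm}

This theorem replaces the surfaces of section used in \cite{CM}, which are specific to three-dimensional flows. A curve of length $T$ can only be expected to stay at distance $1/T$ from most of its other points. Hence a pseudo-orbit with jumps of size $\kappa$ can be corrected directly in $C^{2,\alpha}$ only if $\kappa\ll T^{-1-\alpha}$. We show that such short closed pseudo-orbits exist. Removing their close returns leaves a few larger jumps, which we eliminate by a linking argument.

\subsection{Organization of the paper}
In Section~\ref{s:gap} we bound from below the spectral gap of robustly hyperbolic closed geodesics (Proposition~\ref{p:gap}). In Section~\ref{s:chains} we construct short closed pseudo-orbits (Proposition~\ref{p:chain}). Section~\ref{s:criterion} contains the closing criterion (Proposition~\ref{p:criterion}). The four main theorems are proved in Section~\ref{s:proofs}.

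\section{The spectral gap of closed geodesics}\label{s:gap}

\subsection{Curves near a closed curve}
We rescale $g$ so that its injectivity radius is at least $100$ and its sectional curvatures lie in $[-\frac1{10},\frac1{10}]$. We equip $SM$ with the Sasaki distance. The measure of a set $A$ is denoted by $|A|$. We write $x\lesssim y$ for $x\leq Cy$, where $C$ may depend on $g$ and on other fixed data, but not on the curves involved or on the asymptotic parameters $\theta,K,\kappa,\rho$.

Let $c$ be a smooth closed unit speed curve with curvature vector $k$, where $|k|\leq1$. For a normal field $\xi$ we set $c_\xi(t):=\exp_{c(t)}\xi(t)$. We denote by $\xi'$ the derivative for the normal connection, and put $R\xi:=R(\xi,\dot c)\dot c$. The speed of $c_\xi$ is
\begin{equation}\label{e:speed}
F(t,\xi,\xi')=1-\langle k,\xi\rangle+q+G,\qquad q:=\tfrac12\big(|\xi'|^2-\langle R\xi,\xi\rangle\big),
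\end{equation}
where $G=O((|\xi|+|\xi'|)^3)$ has uniformly bounded derivatives in $(\xi,\xi')$ near the origin. The $C^1$-small critical points of the length $\int(1+u(c_\xi))F\,dt$ are reparametrized closed geodesics of $g_u$.

We set $L\xi:=-\xi''-R\xi$, and call Jacobi fields the solutions of $LJ=0$. If $I$ is a unit interval and $E\subset I$ has measure at least $\frac12$, they satisfy
\begin{equation}\label{e:observe}
\|J\|_{C^1(I)}^2\lesssim\int_E|J|^2\,dt.
\end{equation}

\subsection{A uniform gap}
Let $c$ be a closed geodesic of period $T$. For $\omega\in S^1$, let $\lambda_1(\omega)\leq\lambda_2(\omega)\leq\dots$ be the eigenvalues of $L$ on complex normal fields with $\xi(t+T)=\omega\xi(t)$. They are continuous in $\omega$ and unchanged under $\omega\mapsto\bar\omega$. One of them vanishes exactly when $\omega$ is a Floquet multiplier \cite{Bot}. By Floquet theory, their values form the spectrum of $L$ on $L^2(\R)$. Thus $c$ is hyperbolic if and only if
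\[
\gap(c):=\min_{j,\omega}|\lambda_j(\omega)|>0 .
\]

\begin{Prop}\label{p:gap}
Under the hypothesis of Theorem~\ref{t:hyp}, the gaps of the closed geodesics of $g$ have a positive lower bound.
\end{Prop}

We need a function that is almost convex everywhere and strictly convex across a given curve. The curve may return arbitrarily close to itself.

\begin{Lemma}\label{l:convex}
Let $\theta>0$ be small, and let $x:[0,\theta^{-2}]\to M$ be a $C^2$ curve with speed in $[\frac12,2]$ and acceleration at most $1$. There is a smooth function $v$ with
\[
\|v\|_{C^1}\lesssim\theta^{15},\qquad \|v\|_{C^2}\lesssim1,\qquad\|v\|_{C^3}\lesssim\theta^{-17},\qquad \Hess v\geq-C\theta g,
\]
such that, for $t$ outside a set of measure $O(\theta)$, we have $\Hess v(\nu,\nu)\geq\frac12|\nu|^2$ for all $\nu\perp\dot x(t)$.
\end{Lemma}

\begin{proof}
Set $r=\theta^{14}$ and $\delta=\theta^{17}$. Call $t$ \emph{bad} if, for some $t'$ with $\dist(x(t),x(t'))\leq3r$, the tangent lines at $t$ and $t'$ make an angle at least $\theta^3$. Cut $x$ into $O(\theta^{-5})$ pieces whose length is a small multiple of $\theta^3$. The times in one piece that are bad because of another given piece form a set of diameter $O(r\theta^{-3})$. So the bad times have measure $O(\theta^{-10}r\theta^{-3})=O(\theta)$.

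Take a maximal $r$-separated set of points $p=x(t)$ with $t$ not bad. At such a point choose normal coordinates $y$ with $\dot x(t)$ along the $y_n$-axis. The curve crosses $B(p,3r)$ at most $O(\theta^{-2})$ times, always at angle $O(\theta^3)$ with this axis. Hence, for $i<n$, the values of $y_i$ on these crossings are covered by $O(\theta^{-2})$ intervals of length $\delta$.

Choose $f_i:\R\to\R$ with $f_i(0)=f_i'(0)=0$ and $|f_i'''|\lesssim\delta^{-1}$, such that $f_i''$ takes values in $[0,1]$, equals $1$ on these intervals, and vanishes outside their $\delta$-neighborhood. On $[-3r,3r]$ we have $|f_i'|\lesssim\theta r$ and $|f_i|\lesssim\theta r^2$. Let $\chi\geq0$ be a cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. The function $v_p:=\chi(y/r)\sum_{i<n}f_i(y_i)$ satisfies
\[
\Hess v_p=\chi(y/r)\sum_{i<n}f_i''(y_i)\,dy_i^2+O(\theta).
\]
The supports have bounded overlap, and $v:=\sum_pv_p$ is as required.
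\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
Suppose that $\theta:=\gap(c)>0$ is very small, and let $\lambda=\pm\theta$ be in the spectrum of $L$. Multiply an approximate eigenfunction by cutoffs $\chi_i$, supported in intervals of length $\theta^{-2}$, with $\sum\chi_i^2=1$ and $|\chi_i'|+|\chi_i''|\lesssim\theta^2$. After normalization and a time shift, one of the products is a real field $\varphi$ supported in $[0,\theta^{-2}]$ with
\[
\|\varphi\|_{L^2}=1,\qquad\|(L-\lambda)\varphi\|_{L^2}\lesssim\theta^2 .
\]
We replace $c$ by an iterate of period $T>\theta^{-2}$, and work with $T$-periodic fields. On these, $\|L^{-1}\|_{L^2\to H^2}\lesssim\theta^{-1}$. Following Combes and Thomas \cite{CT}, note that this bound survives conjugation of $L$ by a weight $e^f$, provided $|f'|+|f''|$ is at most a small multiple of $\theta$. Weights decaying away from an arbitrary point give
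\begin{equation}\label{e:CT}
\|L^{-1}\|_{C^0\to C^2}\lesssim\theta^{-2}.
\end{equation}

We first change the index by a rank one perturbation. The field $\psi:=L^{-1}\varphi$ satisfies $\lambda\psi=\varphi+O(\theta)$ in $L^2$. Set $L_1:=L-2\lambda\langle\cdot,\varphi\rangle\varphi$. The splitting $\R\psi\oplus\varphi^\perp$ is orthogonal for the quadratic forms of both $L$ and $L_1$. These forms agree on $\varphi^\perp$. They have opposite signs on $\psi$, because $1-2\lambda\langle\psi,\varphi\rangle=-1+O(\theta)$. Therefore
\begin{equation}\label{e:index}
\operatorname{ind}(L_1)=\operatorname{ind}(L)+\operatorname{sign}\lambda .
\end{equation}
The formula
\[
L_1^{-1}=L^{-1}+\frac{2\lambda\langle\cdot,\psi\rangle\psi}{1-2\lambda\langle\psi,\varphi\rangle}
\]
gives $\|L_1^{-1}\|\lesssim\theta^{-1}$, and so $\langle|L_1|\zeta,\zeta\rangle\gtrsim\theta\|\zeta\|_{H^1}^2$. In particular, adding $O(\theta^2)\|\zeta\|^2_{H^1}$ to the form of $L_1$ does not change its index.

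We now realize this change by a metric. Let $B:=\{\|\xi\|_{C^2}\leq\theta^5\}$. For $\xi\in B$, Lemma~\ref{l:convex} applied to $c_\xi|_{[0,\theta^{-2}]}$ gives a function $v$ such that, for all periodic fields $\zeta$,
\begin{equation}\label{e:convex}
\int_0^T\Hess v(\hat\zeta,\hat\zeta)\,dt\geq\tfrac14\langle\zeta,\varphi\rangle^2-C\theta\|\zeta\|_{H^1}^2,\qquad \hat\zeta:=d\exp_\xi(\zeta).
\end{equation}
Here we used $\|\zeta\|_{C^0}\lesssim\|\zeta\|_{H^1}$ on the exceptional times. After doubling $C$, the same $v$ works on a neighborhood of $\xi$. Inequality \eqref{e:convex} and the norm bounds of the lemma are convex conditions on $v$. A partition of unity on $B$ thus yields a continuous map $\xi\mapsto v_\xi\in C^\infty(M)$ satisfying all of them. We set
\[
u(s,\xi):=-8s\lambda v_\xi,\qquad s\in[0,1].
\]
These functions have $C^1$ norm $O(\theta^{16})$ and $C^{2,1/20}$ norm $O(\theta^{3/20})$.

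The curve $c_\xi$ is a geodesic of $g_u$ if and only if $L\xi=N(\xi,u)$, where $N$ is a smooth function of $t,\xi,\xi'$ and the 1-jet of $u$ at $c_\xi$, with $|N|\lesssim|\xi|^2+|\xi'|^2+|du|$. By \eqref{e:CT}, the compact map
\[
(s,\xi)\mapsto L^{-1}N(\xi,u(s,\xi))
\]
sends $[0,1]\times B$ into the interior of $B$, and for $s=0$ its only fixed point is $\xi=0$. By the Leray--Schauder continuation theorem \cite{LS}, a connected set of fixed points joins $(0,0)$ to some $(1,\xi_1)$.

The corresponding closed geodesics are hyperbolic by hypothesis. So their Morse index is locally constant, and equals $\operatorname{ind}(L)$ throughout. On the other hand, the Hessian of the length at $\xi_1$ is
\[
\langle L\zeta,\zeta\rangle-8\lambda\int_0^T\Hess v_{\xi_1}(\hat\zeta,\hat\zeta)\,dt+O(\theta^5)\|\zeta\|^2_{H^1}.
\]
By \eqref{e:convex}, up to $O(\theta^2)\|\zeta\|_{H^1}^2$, this is at least $\langle L_1\zeta,\zeta\rangle$ if $\lambda<0$, and at most $\langle L_1\zeta,\zeta\rangle$ if $\lambda>0$. By \eqref{e:index} its index differs from $\operatorname{ind}(L)$, a contradiction.
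\end{proof}

\section{Short closed pseudo-orbits}\label{s:chains}

Let $\Phi:=\phi_1$ and $d:=2n-1$. We fix an open coordinate cube $O\subset SM$, identified with $(0,1)^d$ in such a way that the Liouville measure, suitably normalized, is Lebesgue measure. A \emph{$\kappa$-chain} of length $T\geq1$ is a sequence $z_0,\dots,z_T$ such that, for each $i$, either $z_{i+1}=\Phi(z_i)$, or both these points lie in $O$ and $|z_{i+1}-\Phi(z_i)|_\infty<\kappa$. It is \emph{closed} if $z_0=z_T\in O$. The length of such chains is studied for general maps in \cite{RW}. Here the invariant volume allows us to beat the bound $T\lesssim1/\kappa$ by a power.

\begin{Prop}\label{p:chain}
Let $K$ be large, and let $Z\subset SM\setminus O$ be a Borel set with $|Z|\leq K^{-16n}$. For some $\kappa\in[K^{-16n},K^{-3n}]$ there is a closed $2\kappa$-chain avoiding $Z$, of length
\[
T\leq (K\kappa)^{-1}\leq\kappa^{-1+10b}.
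\]
\end{Prop}

If there were no such chain, we could cut $SM$ into tiny pieces with little boundary, against the isoperimetric inequality. We give $(-1,1)^d$ its uniform probability measure. For a finite Borel partition $\PP$ of $SM\setminus Z$, we set
\begin{align*}
D(\PP)&:=\sum_{A\in\PP}|A\setminus\Phi^{-1}(A)|,\\
\pi_\kappa(\PP)&:=\big|\{(w,v)\in O\times(-1,1)^d\mid w+\kappa v\in O\text{ is not in the piece of }w\}\big|.
\end{align*}
Since $O$ is convex, $\pi_{j\kappa}\leq j\pi_\kappa$ for all integers $j\geq1$. The next lemma adapts the region growing method from graph theory \cite{LR}, in the directed form introduced by Seymour \cite{Sey}.

\begin{Lemma}\label{l:cut}
Let $\kappa$ be small, and let $H\geq\log(1/\kappa)$ be an integer. Assume that no closed $2\kappa$-chain of length at most $2H$ avoids $Z$. Then one can split every piece $A\in\PP$ with $|A\cap O|\geq\kappa$ into two pieces, each containing at most $\frac45$ of the measure of $A\cap O$, so that the new partition $\PP'$ satisfies
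\[
D(\PP')\leq3D(\PP)+4\mu,\qquad\pi_\kappa(\PP')\leq\pi_\kappa(\PP)+3D(\PP)+4\mu,
\]
where $\mu\lesssim\log(1/\kappa)/H$.
\end{Lemma}

\begin{proof}
Fix $A$, and set $D_A:=|A\setminus\Phi^{-1}(A)|$. Let $\iota(w,v):=w+\kappa v$ if both $w$ and $w+\kappa v$ lie in $A\cap O$, and $\iota(w,v):=w$ otherwise. By the symmetry $(w,v)\leftrightarrow(w+\kappa v,-v)$, the map $\iota$ pushes the product measure to the Liouville measure. Define the flux
\[
f(B,B'):=|B\cap\Phi^{-1}(B')|+\big|\{(z,v)\mid z\in B,\ \iota(\Phi(z),v)\in B'\}\big|.
\]
Then $f(B,SM)=f(SM,B)=2|B|$, so the flux out of any set equals the flux into it. For $A$, this flux is $2D_A$.

We remove sets from $A$ one at a time. Let $A'$ be what remains, and assume $|A'\cap O|\geq\frac12|A\cap O|$. Choose $\Sigma\subset A'\cap O$ inside a cube of side $\kappa/2$, with $|\Sigma|\gtrsim\kappa^{d+1}$. Let $R_i^+\supset\Sigma$ be the set of points reached from $\Sigma$ by $\kappa$-chains in $A'$ of length at most $i$. Let $R_i^-\supset\Sigma$ be the set of points from which $\Sigma$ is reached in this way.

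A point of $R^+_H\cap R_H^-$ outside $\Sigma$ would give a closed $2\kappa$-chain of length at most $2H$. Hence, for one of the two signs,
\[
|R^\pm_H\cap O|\leq\tfrac12|A\cap O|+\kappa^d .
\]
For that sign, some $i<H$ satisfies $|R^\pm_{i+1}|\leq(1+\mu_0)|R_i^\pm|$, with $\mu_0:=C\log(1/\kappa)/H$. We remove $R:=R_i^\pm$. If the sign is $+$, then $f(R,A'\setminus R)\leq2\mu_0|R|$. If it is $-$, then $f(A'\setminus R,R)\leq2\mu_0|R|$.

We stop as soon as the union $B$ of the removed sets of one sign contains a quarter of the measure of $A\cap O$. It then contains at most $\frac45$ of it. Suppose that this sign is $+$, the other case being symmetric. Flux from a set $R\subset B$ to $A\setminus B$ goes either to what remained when $R$ was removed, or to a set of sign $-$ removed earlier. Both kinds have been bounded, so
\[
f(B,A\setminus B)\leq2\mu_0|A|,\qquad f(A\setminus B,B)\leq2\mu_0|A|+2D_A,
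\]
where the second inequality follows from the balance of the flux.

Splitting $A$ into $B$ and $A\setminus B$ increases $D$ by at most the sum of these two fluxes. It increases $\pi_\kappa$ by at most this sum plus $D_A$. Indeed, if $w$ and $w+\kappa v$ are newly separated, then $\Phi^{-1}(w)$ lies either outside $A$ or on the other side from one of them. We conclude by summing over $A$, with $\mu:=\mu_0|SM|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:chain}]
Let $\kappa_j:=4^jK^{-16n}$ for $0\leq j\leq J:=\lfloor13n\log_4K\rfloor$, and suppose that none of these values works. Start from the trivial partition $\PP_0$. Obtain $\PP_{j+1}$ from $\PP_j$ by Lemma~\ref{l:cut}, with $\kappa=\kappa_j$ and $H=\lfloor(2K\kappa_j)^{-1}\rfloor$. We may take $\mu=\mu_j:=CK\kappa_j\log K$. Since $D(\PP_0)\leq|Z|$, induction gives $D(\PP_j)\leq4\mu_j$, and then
\[
\frac{\pi_{\kappa_{j+1}}(\PP_{j+1})}{\kappa_{j+1}}\leq\frac{\pi_{\kappa_{j}}(\PP_{j+1})}{\kappa_{j}}\leq\frac{\pi_{\kappa_j}(\PP_j)}{\kappa_j}+16CK\log K .
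\]
So $\pi_r(\PP_J)\leq\frac14$ for some multiple $r$ of $\kappa_J$ comparable to $(K\log^2K)^{-1}$. Hence some piece contains half of a cube of side $2r$, and has measure at least $r^d\gg K^{-2n}$ in $O$. By construction, however, every piece has measure at most $\max\{(4/5)^J,\kappa_J\}$ in $O$. This is $O(K^{-2n})$, because $13\log_4(5/4)>2$.
\end{proof}

\section{A closing criterion}\label{s:criterion}

\subsection{The statement}
For small $\rho>0$ we set
\[
X:=\rho^{1-b},\qquad m:=\rho^{3\alpha-b},\qquad Y:=\sqrt m\,X,\qquad a:=3\rho X,
\]
so that $ma=3\rho^{3\alpha}X^2$.

\begin{Prop}\label{p:criterion}
Fix $C_0,\epsilon>0$, and let $\rho$ be small enough. Let $c$ be a smooth closed unit speed curve, with length in $[10,C_0/\rho]$ and curvature $|k|\leq C_0\rho$. Let $E$ be a Borel set of times, $I_1,\dots,I_8$ unit time intervals, and $u_0$ a smooth function, such that:
\begin{itemize}
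\item[(a)] The set $E$ has measure at least $\frac12$ in every unit interval. For $t\in E$ and $r\in[X,1]$, the curve spends time at most $mr^2/X$ in $B(c(t),r)$.
\item[(b)] $\|u_0\|_{C^1}\leq\rho$ and $\|u_0\|_{C^2}\leq\rho^{2b}$.
\item[(c)] Along $c$ we have $(\nabla u_0)^\perp-(1+u_0)k=e_1+e_2$, where $\|e_2\|_{L^1}\leq\rho^{1+b}$, $|e_1|\leq C_0\rho$, and $e_1$ vanishes outside $E\cap\bigcup_jI_j$.
\end{itemize}
Then there are $v$ with $\|v\|_{C^{2,\alpha}}\leq\epsilon$ and $\xi$ with $\|\xi\|_{C^1}\leq\sqrt\rho$ such that $c_\xi$ is a closed geodesic of $g_{u_0+v}$.
\end{Prop}

Nothing is assumed about the linearized flow along $c$. The proof follows the scheme of the saddle point theorem \cite{Rab}, applied to a convex family of length functionals at once. If none of them has a critical point, a single deformation decreases them all. Such a deformation can hardly move the curve, since it must lose length to enter any ball that the curve does not yet visit.

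\subsection{The functionals}
With the notation of \eqref{e:speed}, let $\chi$ be a fixed cutoff function of $(|\xi|^2+|\xi'|^2)/\rho$, equal to $1$ near $0$. Set $F_1:=1+\chi\cdot(F-1)\in[\frac12,2]$. On the space $H^1$ of periodic normal fields, we define
\begin{gather*}
Q(\xi):=\int q\,dt,\qquad M_v(\xi):=\int v(c_\xi)F_1\,dt,\\
S(\xi):=\int\big(-\langle k,\xi\rangle+q+\chi G\big)\,dt+M_{u_0}(\xi)-M_{u_0}(0).
\end{gather*}
Where $\chi=1$, the functional $S+M_v$ is the $g_{u_0+v}$-length up to a constant. The second derivatives of $\chi G$ are $O(\sqrt\rho)$, and those of $F_1$ are $O(1)$. By (b) and (c),
\begin{equation}\label{e:Taylor}
S(\xi)=Q(\xi)+\int\langle e_1+e_2,\xi\rangle\,dt+O\big(\rho^{2b}\|\xi\|_{H^1}^2\big).
\end{equation}

For each dyadic $h\in[\rho^2,X]$, let $\NN_h$ be a maximal $h$-separated subset of $M$. For $p\in\NN_h$, let $v_p\geq0$ be a standard bump function supported in $B(p,3h)$, equal on $B(p,2h)$ to a small multiple of $\epsilon h^{2+\alpha}$. Let $\BB$ be the convex hull of the functions $\sum_{p\in\NN_h}\pm v_p$, for all $h$ and all choices of signs. It is a finite dimensional compact set. Its elements satisfy $\|v\|_{C^{2,\alpha}}\leq\epsilon$ and $\|v\|_{C^1}\leq X$.

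We measure displacements with the quadratic form
\[
P(\xi):=\frac1m\int_E|\xi|^2\,dt+\sum_i\Big(\int\langle f_i,\xi\rangle\,dt\Big)^2 .
\]
The $f_i$ are boundedly many bounded fields. One of them is $e_1/\rho$. The others are the fields $\mathbf 1_{E\cap I_j}J$, where $J$ runs over a basis of Jacobi fields on $I_j$ with orthonormal initial data.

On a unit interval $I$ we have $\int_I|\xi|^2\leq4\int_{E\cap I}|\xi|^2+2\int_I|\xi'|^2$. Since $|R|\leq\frac1{10}$, there is a constant $C_1$ with
\begin{equation}\label{e:Garding}
\|\xi\|_{H^1}^2\lesssim Q(\xi)+C_1mP(\xi).
\end{equation}
We diagonalize the compact form $P$ with respect to the right-hand side. This gives a splitting $H^1=H^-\oplus H^+$, orthogonal for both $Q$ and $P$, such that $Q\geq0$ on $H^+$, the space $H^-$ is finite dimensional, and $-C_1mP\leq Q<0$ on $H^-\setminus\{0\}$.

Note that $\rho^{2b}mX^2=\rho^{1+3\alpha}X$, and that $|\int\langle e_2,\xi\rangle|\lesssim\rho^2+\rho^{2b}\|\xi\|^2_{H^1}$. Hence \eqref{e:Taylor} and \eqref{e:Garding} imply
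\begin{equation}\label{e:SQ}
|S-Q|\leq\tfrac12|Q|+a\qquad\text{on }\{P\leq4X^2\}.
\end{equation}
Consequently $|Q|\leq6a$ and $\|\xi\|_{H^1}\lesssim Y$ on the set
\[
\Omega:=\big\{\xi\in H^1\mid P(\xi)\leq4X^2,\ |S(\xi)|\leq2a\big\}.
\]

\subsection{The cost of moving a curve}

\begin{Lemma}\label{l:rigid}
Let $\xi_\tau$, $\tau\in[0,1]$, be a continuous path in $\Omega$, with $\xi_0\in H^-$ and $P(\xi_0)\leq X^2$. Assume that, for every $h$,
\begin{equation}\label{e:osc}
\sum_{p\in\NN_h}\osc_\tau M_{v_p}(\xi_\tau)\leq4a .
\end{equation}
Then $P(\xi_1-\xi_0)\leq X^2/4$.
\end{Lemma}

\begin{proof}
We first bound $\xi_0$ on the intervals $I_j$. Expanding $\xi_0$ in a basis of $H^-$ that diagonalizes $P$ and $Q$, we obtain, for all $\zeta$,
\[
Q(\xi_0,\zeta)^2\leq C_1m\,|Q(\xi_0)|\,P(\zeta)\lesssim ma\,\|\zeta\|_{L^2}^2 .
\]
Thus $\|L\xi_0\|_{L^2}\lesssim X$, and on $I_j$ the field $\xi_0$ is within $O(X)$ of a Jacobi field. That Jacobi field is $O(X)$, by \eqref{e:observe} and the inequalities $|\int\langle f_i,\xi_0\rangle|\leq X$. Hence $|\xi_0|\leq C_2X$ on $\bigcup_jI_j$.

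Let $\Delta:=\xi_1-\xi_0$. For dyadic $r$ with $\rho^{3/2}\leq r\lesssim Y$, set
\[
E_r:=\big\{t\in E\mid r\leq|\Delta(t)|<2r,\ |\xi_0(t)|\leq20r+C_2X\big\}.
\]
At times of $E$ that belong to no $E_r$, we have $|\Delta|\leq2\rho^{3/2}$ or $|\Delta|\leq|\xi_0|/10$. On $\bigcup_jI_j$, the first inequality holds at all such times.

Fix $r$, and put $m_r:=m\max\{1,r/X\}$. Choose a dyadic $h$ comparable to $\epsilon_1r/m_r$, where $\epsilon_1$ is a small constant. Then $h\gtrsim\rho^{3/2+b}\gg Y^2$. Fields in $\Omega$ vary by $O(Y\sqrt s)$ in time $s$, which is negligible compared with $s$ when $s\geq h/10$. So at these scales the curves $c_{\xi_\tau}$ move with almost unit speed. We cut the time circle into intervals of length between $\frac12$ and $1$, which we call blocks.

Let $t\in E_r$, and let $B_t$ be a ball of radius $Cr$ around $c_{\xi_0}(t)$. At most $O(m_r)$ blocks of $c_{\xi_0}$ meet $B_t$. Indeed, $|\xi_0|$ reaches $X$ on only $O(Y^2/X^2)=O(m)$ blocks. On any other block meeting $B_t$, the curve $c$ comes within $O(r+X)$ of $c(t)$, and (a) bounds the number of these. It follows that at most $O(m_rr/h)=O(\epsilon_1(r/h)^2)$ points of $\NN_h\cap B_t$ lie within $3h$ of $c_{\xi_0}$.

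On the other hand, $|\Delta|\geq r/2$ on $[t,t+r]$. For each $t'$ in this interval, the path $\tau\mapsto c_{\xi_\tau}(t')$ travels a distance $\gtrsim r$ inside the normal disk at $c(t')$. The disks at times $t'$ and $t''$ are at distance $\gtrsim|t'-t''|$. So these paths pass within $h$ of $\gtrsim(r/h)^2$ distinct points of $\NN_h\cap B_t$. If $\epsilon_1$ is small, at least half of these points $p$ satisfy $M_{v_p}(\xi_0)=0$, and therefore
\[
\osc_\tau M_{v_p}(\xi_\tau)\gtrsim h^{3+\alpha}.
\]
By \eqref{e:osc}, only $O(ah^{-3-\alpha})$ points of $\NN_h$ satisfy this inequality.

Let $E'\subset E_r$, and suppose that for each $p$ the times $t\in E'$ with $p\in B_t$ lie in at most $\nu$ blocks. These times have measure $O(\nu r)$. Counting the pairs $(t,p)$ in two ways, we get $|E'|(r/h)^2\lesssim\nu r\,ah^{-3-\alpha}$. Since $h^{-\alpha}\leq\rho^{-2\alpha}$, this gives
\begin{equation}\label{e:level}
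|E'|\lesssim\nu\,\frac{\rho^{\alpha}X^2}{r\min\{r,X\}} .
\end{equation}

For $E'=E_r$ we can take $\nu\lesssim m$ if $r\leq X$. If $r\geq X$ we can take $\nu\lesssim mX^2/r^2$, because $|\Delta|$ reaches $r$ on only $O(Y^2/r^2)$ blocks. In both cases
\[
m^{-1}r^2|E_r|\lesssim\rho^\alpha X^2 .
\]
For $E'=E_r\cap I_j$ we have $\nu\lesssim1$ and $|E'|\leq1$, so that
\[
r\,|E_r\cap I_j|\lesssim\rho^{\alpha/2}X .
\]
There are $O(\log(1/\rho))$ values of $r$, and $c$ has length $O(1/\rho)$. We conclude that
\[
P(\Delta)\leq\tfrac1{100}P(\xi_0)+C\rho^2+C\rho^\alpha\log^2(1/\rho)\,X^2\leq X^2/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:criterion}]
It suffices to find $v\in\BB$ such that $S+M_v$ has a critical point $\xi\in\Omega$. Indeed, let $p$ be the $\xi'$-derivative of the integrand along such a $\xi$. We have $|p-\xi'|\leq\frac12|\xi'|+O(Y)$, and the Euler--Lagrange equation gives $|p'|\lesssim Y+|\xi'|$. Since $\|\xi\|_{H^1}\lesssim Y$, it follows that $\|\xi\|_{C^1}\lesssim Y\ll\sqrt\rho$. So the cutoff is inactive, and $c_\xi$ is a closed geodesic.

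Assume that there is no such pair $(v,\xi)$. The integrands are uniformly convex in $\xi'$, the set $\BB$ is compact, and $\Omega$ is closed and bounded. Therefore any sequence in $\BB\times\Omega$ along which $\nabla(S+M_v)(\xi)\to0$ has a strongly convergent subsequence. It follows that these gradients are bounded away from zero.

For $\xi\in\Omega$, let $y$ be the element of least norm of the compact convex set $\{\nabla(S+M_v)(\xi)\mid v\in\BB\}$. The vector $-2y/\|y\|^2$ has inner product at most $-2$ with every element of this set. A partition of unity gives a bounded, locally Lipschitz vector field $W$ near $\Omega$ such that $d(S+M_v)W\leq-1$ for all $v\in\BB$. Choosing the signs in the definition of $\BB$ suitably, we obtain, for every $h$,
\begin{equation}\label{e:descent}
1+\sum_{p\in\NN_h}|dM_{v_p}W|\leq-dS\,W .
\end{equation}

Let $D:=\{\xi\in H^-\mid P(\xi)\leq X^2\}$. By \eqref{e:SQ}, $S\leq a$ on $D$. For $\xi\in D$ with $S(\xi)\leq-2a$, set $\Psi(\xi):=\xi$. Otherwise, follow the flow of $W$ from $\xi$. As long as the orbit stays in $\Omega$, inequality \eqref{e:descent} implies \eqref{e:osc}, and Lemma~\ref{l:rigid} keeps the orbit in $\{P\leq\frac94X^2\}$. So the orbit reaches the level $S=-2a$, at a point $\Psi(\xi)$.

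The map $\Psi$ is continuous, and $P(\Psi(\xi)-\xi)\leq X^2/4$. Let $\Pi$ be the projection onto $H^-$ along $H^+$. Then $\xi\mapsto\xi-\Pi\Psi(\xi)$ maps $D$ into itself, and Brouwer's theorem gives $\xi\in D$ with $\Psi(\xi)\in H^+$. Now \eqref{e:SQ} yields $S(\Psi(\xi))\geq-a$, whereas $S\circ\Psi\leq-2a$. This is a contradiction.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Closed geodesics away from a hyperbolic set}
We remove single jumps with an elementary conformal steering lemma, in the spirit of \cite{Rif}.

\begin{Lemma}\label{l:steer}
Let $\gamma:[0,1]\to M$ be a unit speed geodesic, with Fermi coordinates $(t,y)$. Let $\delta$ be small, and let $z\in SM$ satisfy $\dist(z,\dot\gamma(1))\leq\delta$. Let $w$ be a smooth function with values in $[0,1]$, supported in $[\frac1{10},\frac9{10}]$, equal to $1$ on a set of measure at least $\frac12$, and with $|w'|\leq1/\delta$.

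Then there is a Jacobi field $J=O(\delta)$ such that, for $u=w(t)\langle J(t),y\rangle$, the geodesic of $g_u$ starting at $\dot\gamma(0)$ reaches $z$ while staying $O(\delta)$-close to $\gamma$ in $C^1$. Its curvature with respect to $g$ is $O(\delta)$, and vanishes outside the support of $w$.
\end{Lemma}

\begin{proof}
For $J,y,y'=O(\delta)$, the geodesic equation reads $y''+Ry=wJ+O(\delta^2)$. Without the error term, the solution with zero initial data satisfies
\[
\langle y'(1),J(1)\rangle-\langle y(1),J'(1)\rangle=\int_0^1 w|J|^2\,dt .
\]
By \eqref{e:observe}, the linear map $J\mapsto(y(1),y'(1))$ has a bounded inverse. By Brouwer's theorem, the nonlinear map attains the data at $t=1$ of the geodesic through $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closing}]
Let $U$ be the $r_0$-neighborhood of $\Lambda$, with $r_0$ small, and choose the cube $O$ disjoint from $U$. We construct curves that satisfy the hypotheses of Proposition~\ref{p:criterion} and almost leave $U$.

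\emph{Step 1. A short chain.}
No basic set in $\Lambda$ is an attractor. Otherwise, by Poincar\'e recurrence, it would contain a neighborhood of itself, and would equal $SM$. Bowen and Ruelle \cite[Prop.~4.4 and Th.~5.6]{BR} proved that, for a basic set of a $C^2$ flow that is not an attractor, the volume of the points closely following one of its orbits for time $t$ decays exponentially in $t$. By shadowing and local maximality, the same holds for the points that stay in $U$ for time $t$. Hence, for $C$ large, the set
\[
Z:=\{z\mid\phi_t(z)\in U\text{ for all }t\in[0,C\log K]\}
\]
has measure at most $K^{-16n}$. Let $(z_j)$ be the chain given by Proposition~\ref{p:chain}, extended periodically, and set $z(t):=\phi_{t-j}(z_j)$ for $t\in[j,j+1)$. We call these unit orbit segments \emph{arcs}. The jumps of $z$ are $O(\kappa)$ and occur only in $O$. Each stay of $z$ in $U$ lasts $O(\log K)$.

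\emph{Step 2. Removing close returns.}
As in the closing lemma \cite{Pug}, we select an extremal return. Let $\beta:=1-5b$. Consider the triples $(s,t,\rho)$ such that
\[
\rho\geq\kappa^{1-3b},\qquad t-s\geq1,\qquad z([s,t])\not\subset U,\qquad\dist(z(s),z(t))\leq\rho .
\]
The triple $(0,T,\kappa^{1-3b})$ shows that the infimum of $\rho^\beta(t-s)$ is at most $\kappa^{2b}$. Fix a triple such that, with $\ell:=t-s$, the number $\rho^\beta(\ell-\frac12)$ does not exceed this infimum. Then $\rho\to0$ as $K\to\infty$, and
\[
\ell\leq\rho^{-\beta},\qquad\kappa\leq\rho^{1+3b},\qquad\log K\lesssim\log(1/\rho).
\]
Moreover, every triple $(s',t',r)$ satisfies
\begin{equation}\label{e:minimal}
t'-s'\geq(\ell-\tfrac12)(\rho/r)^\beta .
\end{equation}

From now on we only consider arcs whose time interval meets $[s,t]$. For two arcs, set
\[
\angle(A,A'):=\inf\{\dist(w,\pm w')\mid w\in A,\ w'\in A'\}.
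\]
If $\angle(A,A')\leq r$ and $r\geq\rho$, then within time $1$ of $A'$ the curve $z$ is $O(r)$-close to the initial vector of $A$ or to its opposite. Inequality \eqref{e:minimal} applies to any two such times with the same sign, unless they are $O(\log K)$ apart. Therefore
\begin{equation}\label{e:count}
\#\{A'\mid\angle(A,A')\leq r\}\lesssim\log(1/\rho)\,(r/\rho)^\beta,\qquad r\geq\rho .
\end{equation}
We also regard arcs as geodesic segments in $M$. If two points of $A$ at distance $h$ are both within $r$ of $A'$, then $\angle(A,A')\lesssim r/h$. So
\begin{equation}\label{e:cross}
\big|\{x\in A\mid\dist(x,A')\leq r\}\big|\lesssim r/\angle(A,A').
\end{equation}

\emph{Step 3. Removing reversed returns.}
Let $\tilde z$ be the $\ell$-periodic extension of $z|_{[s,t)}$. A \emph{reversal} is a pair of times $p<q$ such that $\dist(\tilde z(p),-\tilde z(q))\leq\rho$ and at least one of these two vectors lies outside $U$. If there is no reversal, set $\hat z:=\tilde z$.

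Otherwise, consider the pairs of reversals $(p,q)$, $(p',q')$ with $p'\geq p+1$ and $q'\geq q+1$. Choose one for which $q'-p$ is within $\frac12$ of its infimum. By periodicity, $q'-p\leq2\ell+1$. Let $\hat z$ be the loop that follows $\tilde z$ from $q$ to $q'$, and then follows $-\tilde z$ backward from $p'$ to $p$.

No reversal $(x,y)$ has both of its times in $[p+1,p'-1]\cup[q+1,q'-1]$. Indeed, if $y\geq q+1$, then the pair $(p,q),(x,y)$ contradicts our choice. If not, then $x<y\leq p'-1$, and the pair $(x,y),(p',q')$ does.

In either case, $\hat z$ runs through each arc boundedly many times, and comes $O(\rho)$-close to $SM\setminus U$. Besides the jumps of $z$, it has at most eight jumps of size $O(\rho)$. We cover the times at distance at most $5$ from these by at most eight disjoint \emph{special intervals}, of bounded length and with endpoints at ends of arcs. If the period of $\hat z$ is bounded, a special interval may be the whole loop. The arcs run during the special intervals are called \emph{special}, and there are $O(1)$ of them. We discard the arcs that $\hat z$ does not use.

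Let $A$ and $A'$ be non-special arcs whose indices differ by at least $4$, and suppose that $A$ ends with a jump. We claim that
\begin{equation}\label{e:separated}
\angle(A,A')\gtrsim\rho .
\end{equation}
Otherwise, the point $z_{j+1}\in O$ following $A$ would be $\rho$-close to $\pm z(t')$, for a time $t'$ within $1$ of $A'$. The sign $+$ contradicts \eqref{e:minimal} with $r=\rho$, since both times lie in $[s+1,t-1]$. The sign $-$ gives a reversal of the kind just excluded.

\emph{Step 4. The small jumps.}
On each special interval, the geodesic with the same initial vector as $\hat z$ stays $O(\rho)$-close to it. This remains true after steering its last unit segment to the final vector by Lemma~\ref{l:steer}. Let $C_3\rho$ bound the resulting displacement, for any choice of $w$.

Call an arc \emph{regular} if its angle with every special arc is at least $C_4\rho$, where $C_4\gg C_3$. By \eqref{e:count}, only $O(\log(1/\rho))$ arcs are not regular.

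Let $\sigma:=\rho^{1+\alpha}$, and let $A$ be a regular arc ending with a jump. Call a point of $A$ \emph{isolated} if its distance is at least $10\sigma$ from all other arcs, and at least $2C_3\rho$ from the special ones. By \eqref{e:count}, \eqref{e:cross}, \eqref{e:separated}, and the inequality $\beta<1$, the other points of $A$ have measure
\[
O\big(\log(1/\rho)\,\sigma/\rho+C_3/C_4\big)\leq\tfrac1{10}.
\]
We apply Lemma~\ref{l:steer} to join the two consecutive points of the chain, with $\delta=O(\kappa)$. We take $w$ supported within $\sigma$ of the isolated points, with $|w^{(i)}|\lesssim\sigma^{-i}$. We cut off the resulting function $u$ at distance $\sigma$ from $A$. This does not affect the steered curve, since $\kappa\ll\sigma$.

Let $u_0$ be the sum of these functions over all such arcs $A$. Their supports are disjoint, and $\|u_0\|_{C^i}\lesssim\kappa\sigma^{1-i}$ for $i=1,2,3$. Hence (b) holds, and
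\[
\|u_0\|_{C^{2,\alpha}}\lesssim\rho^{1+3b-(1+\alpha)^2}\longrightarrow0 .
\]
The remaining arcs that end with a jump are steered with any fixed $w$, without adding anything to $u_0$. We use the same steered arc at each passage of $\hat z$, in either direction.

\emph{Step 5. The large jumps.}
For $r\geq\rho$, the number of arcs meeting $B(x,10r)$, averaged over the points $x$ of a given arc, is $O(\log(1/\rho)(r/\rho)^\beta)$, by \eqref{e:count} and \eqref{e:cross}. Let $\epsilon_2$ be a small constant. Call $x$ \emph{good} if this number is at most $\epsilon_2mr/X$ for all $r\in\{X,2X,4X,\dots\}$. By Markov's inequality, the points of an arc that are not good have measure
\[
O\big(\log(1/\rho)\,(X/\rho)^\beta/m\big)=O\big(\log(1/\rho)\,\rho^{2\alpha}\big).
\]
We now replace $\hat z$ on each special interval as described in Step~4, with $|w'|\lesssim1/X$, and with $w$ supported at points within $2X$ of good points.

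This produces a smooth closed curve $c$, of length $O(1/\rho)$ and curvature $O(\rho)$, which is $O(\rho)$-close to $\hat z$. Its length is at least $10$, by the bound on the injectivity radius. Let $E$ be the set of times at which $c$ is within $3X$ of a good point. Then (a) holds, provided $\epsilon_2$ is small.

Along the regular arcs, $c$ is a geodesic of $g_{u_0}$. Near the rest of $c$, the function $u_0$ vanishes. We take $e_1:=-k$ on the special intervals and $e_2:=-k$ on the other non-regular arcs. Then $\|e_2\|_{L^1}\lesssim\kappa\log(1/\rho)$, and (c) holds.

Given $\epsilon>0$ and $K$ large, Proposition~\ref{p:criterion} provides a closed geodesic of $g_{u_0+v}$, with $\|u_0+v\|_{C^{2,\alpha}}\leq2\epsilon$. It passes within $O(\sqrt\rho)$ of $SM\setminus U$. So it leaves the $r_0/2$-neighborhood $V$ of $\Lambda$.
\end{proof}

\subsection{Elliptic closed geodesics and stability}

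\begin{proof}[Proof of Theorem~\ref{t:hyp}]
By Proposition~\ref{p:gap}, there is $\theta_0>0$ such that $\|L\zeta\|_{L^2}\geq\theta_0\|\zeta\|_{L^2}$ for all compactly supported normal fields along any closed geodesic $\R\to M$. This inequality passes to the geodesics in $\overline{\Per(g)}$. If $J$ is a bounded Jacobi field along one of them and $\chi$ is a cutoff function, then $\|L(\chi(t/N)J)\|_{L^2}^2=O(1/N)$. Hence $J=0$.

A linear flow over a compact chain recurrent base is hyperbolic if it has no nonzero bounded orbit \cite{Sel, CFS}. We apply this to $d\phi_t$ on the contact distribution over $\overline{\Per(g)}$.
\end{proof}

The last ingredient concerns a single closed geodesic, and its proof follows classical lines.

\begin{Lemma}\label{l:elliptic}
Assume that $g$ has a non-hyperbolic closed geodesic.
\begin{itemize}
\item[(i)] There are arbitrarily $C^\infty$-small $u$ such that $g_u$ has conjugate points, and every metric $C^2$-close to $g_u$ has an elliptic closed geodesic.
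\item[(ii)] There are arbitrarily $C^{2,\alpha}$-small $u$ such that $g_u$ has uncountably many closed geodesics.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\gamma$ be a prime non-hyperbolic closed geodesic, of period $T$. Near an arc through which it passes only once, let $v$ be a cutoff of $\frac12w(t)|y|^2$ in Fermi coordinates, where $w\geq0$ is a bump function. Then $\gamma$ is a geodesic of $g_{sv}$, with Jacobi operator $L+sw$. An eigenfunction cannot vanish on an interval, so the eigenvalues $\lambda_j(\omega,s)$ are strictly increasing in $s$. In particular, $1$ is not a multiplier for small $s\neq0$.

Let $\lambda_j(\omega_0,0)=0$. Choose a non-real root of unity $\omega_1$ close to $\omega_0$ that is not a multiplier of $\gamma$. Then $\lambda_j(\omega_1,s_1)=0$ for some small $s_1\neq0$.

(i) For $s=s_1/2$, the function $\lambda_j(\cdot,s)$ has opposite signs at $\omega_0$ and $\omega_1$. So it takes both signs on the open upper half circle. The closed geodesic is non-degenerate, and it persists with this property under $C^2$-small perturbations. Hence it remains elliptic. Since the Jacobi operator is not nonnegative, $\gamma$ has conjugate points.

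(ii) We replace $g$ by $g_{s_1v}$. Let $N$ be the order of $\omega_1$. There is a real $NT$-periodic Jacobi field $J$ whose translates $J(\cdot+iT)$, $0\leq i<N$, are distinct. Choose a short interval $I$ such that $\gamma$ passes only once through $\gamma(I)$, and on which $J$ differs everywhere from $0$ and from its other translates.

Let $\delta$ be small, and let $\varsigma$ range in a small fixed interval around $1$. Starting from the end of $I$, follow the geodesic with initial data $\delta\varsigma(J,J')$ for $N$ turns, and close it over $I$ with a cutoff function. We obtain closed curves $y=\delta\varsigma J+O(\delta^2)$. Their curvature $k$ is $O(\delta^2)$, and is supported in the last passage over $I$. In the coordinates $(t,y/\delta)$, these last passages fill a strip that converges smoothly, as $\delta\to0$, to an embedded surface disjoint from the other passages.

The curves are geodesics of $e^{2f}g$ provided $(\nabla f)^\perp=k$ along them. We define $f$ on the strip by integrating $k$ along the orthogonal trajectories of the curves, starting from $\varsigma=1$. These trajectories have length $O(\delta)$. We then extend $f$ to a neighborhood of the strip with the prescribed normal derivative, and cut it off away from the other passages. In the rescaled coordinates, $f$ and its derivatives are $O(\delta^3)$. Hence $\|f\|_{C^{2,\alpha}}=O(\delta^{1-\alpha})$.
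\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The Anosov property is $C^2$-open \cite{Ano}. By Lemma~\ref{l:elliptic}(i), it remains to prove the following: if all closed geodesics of $g_u$ are hyperbolic for every sufficiently $C^{2,\alpha}$-small $u$, then $g$ is Anosov.

By Theorem~\ref{t:hyp}, the set $\Lambda:=\overline{\Per(g)}$ is hyperbolic. Nearby periodic points of $\Lambda$ are joined by transverse heteroclinic orbits in both directions, and these orbits lie in $\Lambda$ by shadowing. So $\Lambda$ has local product structure, and is a finite disjoint union of basic sets; see \cite[Section~3.4]{CM} and \cite{FH}. Suppose that $\Lambda\neq SM$.

Let $V$ be as in Theorem~\ref{t:closing}, shrunk to a compact isolating neighborhood of $\Lambda$. If $u$ is sufficiently $C^1$-small, no complete geodesic of $g_u$ contained in $V$ touches $\partial V$. Otherwise a limit of such geodesics would be an orbit of $\phi_t$ contained in $V$, hence in $\Lambda$, and meeting $\partial V$.

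Theorem~\ref{t:closing} provides a small $u$ and a closed geodesic $\gamma_1$ of $g_u$ not contained in $V$. All closed geodesics of the metrics $g_{su}$, $s\in[0,1]$, are non-degenerate. So $\gamma_1$ continues to a family $\gamma_s$ of closed geodesics of $g_{su}$. The length of $\gamma_s$ has bounded logarithmic derivative, and therefore the family extends down to $s=0$.

The set of $s$ such that $\gamma_s\subset V$ is closed. It is open by the previous observation on $\partial V$. It contains $0$, because $\gamma_0\subset\Lambda$, and it does not contain $1$. This contradiction shows that $\Lambda=SM$, that is, that $g$ is Anosov.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stability}]
Anosov metrics form a $C^2$-open set and are structurally stable \cite{Ano}, and they have no conjugate points \cite{Kli}. So (i) implies the other three conditions.

Conversely, assume that $g$ is not Anosov. Theorem~\ref{t:main} shows that (iii) fails, and then Lemma~\ref{l:elliptic}(i) shows that (iv) fails. By Lemma~\ref{l:elliptic}(ii), every $C^{2,\alpha}$-neighborhood of $g$ contains a metric with uncountably many closed geodesics. By the bumpy metric theorem \cite{Ano2}, it also contains a metric whose closed geodesics are all non-degenerate, and hence countable in number. The two geodesic flows are not orbit equivalent, so (ii) fails.
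\end{proof}

\end{document}
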